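\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
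\newcommand{\NN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ounr}{\mathcal{O}_{\mathrm{unr}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\hat{\mathfrak{g}}}
\newcommand{\fb}{\hat{\mathfrak{b}}}

\title[The homology of affine Deligne-Lusztig varieties]{The homology of affine Deligne-Lusztig varieties in the affine Grassmannian of unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the dimension formula for affine Deligne-Lusztig varieties from the top degree of the homology to all degrees. For every unramified group, every $\mu$ and every $b$, basic or not, we express the multiplicities and higher Ext-multiplicities of the trivial representation of $J_b(F)$ in each homology group of $X_{\le\mu}(b)$ by weight multiplicities of the dual group. We do the same for all Iwahori-spherical representations with regular Langlands parameter, and we show that regularity cannot be dropped.
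\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field with uniformiser $\varpi$ and residue field of order $q$. Let $L$ be the completion of its maximal unramified extension and $\sigma$ the Frobenius of $L/F$. We fix a connected reductive group $G$ over $O_F$ with a maximal torus and a Borel subgroup $T\subset B$, and put $K=G(O_L)$. For a dominant $\mu\in X_*(T)$ and $b\in G(L)$ we consider the perfect schemes
\[
 X_\mu(b)=\{gK;\ g^{-1}b\sigma(g)\in K\mu(\varpi)K\},\qquad X_{\le\mu}(b)=\bigcup_{\mu'\le\mu}X_{\mu'}(b).
\]
The $\sigma$-centraliser $J=J_b(F)$ of $b$ acts on them. Write $\nu$ for the dominant Newton point of $b$, $\kappa\in\pi_1(G)_\sigma$ for its Kottwitz point and $\defect_G(b)=\rk_FG-\rk_FJ_b$. If $X_\mu(b)$ is nonempty, its dimension is
\begin{equation}\label{eq dim}
 d:=\langle\rho,\mu-\nu\rangle-\tfrac12\defect_G(b),
\end{equation}
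where $\rho$ is the half-sum of the positive roots. This is due to G\"ortz, Haines, Kottwitz and Reuman \cite{GHKR} and Viehmann \cite{Vie06} for split groups, to Hamacher \cite{Ham} for unramified groups, and to Zhu \cite{Zhu17} in mixed characteristic.

Formula (\ref{eq dim}) gives the top degree of the homology. Our aim is a formula for all degrees. Let $\Lambda=\overline{\QQ}_\ell$ with $\ell\nmid q$. Denote by $\IC_\mu$ the pullback of the intersection complex of the Schubert variety of $\mu$ along $gK\mapsto Kg^{-1}b\sigma(g)K$, normalised to be $\Lambda$ in degree $0$ on $X_\mu(b)$. We put
\[
 H_k=H_k(X_{\le\mu}(b)):=\varinjlim_Z H^k(Z,\IC_\mu)^\vee ,
\]
where $Z$ runs through the quasi-compact closed subschemes. For minuscule $\mu$, which is the case of Rapoport-Zink spaces, this is the ordinary homology. It is a smooth representation of $J$. For an irreducible smooth representation $\pi$ of $J$ let
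\[
 P(\mu,b,\pi):=\sum_{k,i}\dim\Ext^i_J(H_k,\pi)\,v^ku^i .
\]
For $\pi=\mathbf 1$ this records the $E_2$-page of the Hochschild-Serre spectral sequence of the quotient $J\backslash X_{\le\mu}(b)$.

Let $\hat G\supset\hat B\supset\hat T$ be the dual group over $\Lambda$ and $V_\mu$ its representation of highest weight $\mu$. The group $\hat S:=\hat T^\sigma$ has character group $X_*(T)_\sigma$, and $V_\mu(\lambda)$ denotes the weight space of $\lambda\in X_*(T)_\sigma$. We use the same letter for a $\sigma$-orbit $a$ of roots of $\hat G$ and for its image in $X_*(T)_\sigma$. Let $\Pi$ be the set of orbits of simple roots. We identify $X_*(T)_\sigma\otimes\QQ$ with $X_*(T)_\QQ^\sigma$. We fix a scalar product $(\ ,\ )$ on $X_*(T)_\QQ$ which is invariant under $\sigma$ and the Weyl group $W$, and write $w_0$ for the longest element of $W$. There is a unique $\eta_b\in X_*(T)_\sigma$ with image $\kappa$ such that
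\begin{equation}\label{eq eta}
 w_0\nu-\eta_b=\sum_{a\in\Pi}\theta_a\,a,\qquad 0\le\theta_a<1 .
\end{equation}
For a tuple $j=(j_a)$ of integers we write $|j|=\sum j_a$.

\begin{theorem}\label{thm main}
For all $\mu$ and all $b$ we have
\[
 P(\mu,b,\mathbf 1)=\sum_{j\in\NN_0^{\Pi}}\dim V_\mu\Big(\eta_b-\sum_a j_aa\Big)\;v^{2d-2|j|}\,(1+u)^{e(j)},
\]
where $e(j)$ is the number of $a\in\Pi$ with $j_a>0$ and $(a,w_0\nu)\neq0$.
\end{theorem}

The leading term is $\dim V_\mu(\eta_b)\,v^{2d}$. Its exponent is the dimension formula. Its coefficient is the number of $J$-orbits of $d$-dimensional components, as conjectured by Chen and Zhu and proven by Nie \cite{Nie22} and Zhou and Zhu \cite{ZZ}. For basic $b$ the theorem says in particular that all higher Ext-groups vanish.

For non-basic $b$ the answer differs from what the usual reduction to a Levi subgroup suggests. Take $G=\mathrm{GL}_2$, $\mu=(2,-1)$ and $b=\mathrm{diag}(\varpi,1)$. Every connected component of $X_{\le\mu}(b)$ is an infinite chain of projective lines, the quotient by $J$ is a nodal curve, and $P=v^2+1+u$. The method of \cite{GHKR} cuts the chain into disjoint affine lines and thus only sees the term $v^2$.

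Theorem \ref{thm main} is deduced from a formula for almost all Iwahori-spherical representations. An irreducible $\pi$ with Iwahori-fixed vectors has a parameter, which is the $\hat G$-conjugacy class of an element $s\in\hat T\sigma$ (see section \ref{sect notation}). We call $s$ \emph{regular} if its centraliser in $\hat G$ is $\hat S$. This holds on a dense open subset of the Bernstein variety of the Iwahori block. Let $\Pi_s$ be the set of $\sigma$-orbits $a$ of roots such that $q$ is an eigenvalue of $\Ad(s)$ on $\bigoplus_{\alpha\in a}\fg_\alpha$.

\begin{theorem}\label{thm regular}
Let $\pi$ be an irreducible Iwahori-spherical representation of $J$ with regular parameter $s$. There are a $W^\sigma$-conjugate $\eta$ of $\eta_b$ and, for each $a\in\Pi_s$, a pair
\[
 (p_a,p'_a)\in\{(1,1),\ (0,u),\ (1,0),\ (1,1+u)\}
\]
such that for all $\mu$
\[
 P(\mu,b,\pi)=\sum_{j\in\NN_0^{\Pi_s}}\dim V_\mu\Big(\eta-\sum_aj_aa\Big)\;v^{2d-2|j|}\prod_{j_a=0}p_a\prod_{j_a>0}p'_a .
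\]
\end{theorem}

The data $\eta$, $p_a$, $p'_a$ are made explicit in section \ref{sect decomposition}. Only even powers of $v$ occur, and one might hope that this is true for every $\pi$. It is not.

\begin{theorem}\label{thm odd}
Let $G$ be split of type $G_2$, let $\lambda_0$ be a regular dominant cocharacter and $b=\lambda_0(\varpi)^m$. For $m\gg0$ there are $\mu$ and an odd $k$ such that $H_k(X_{\le\mu}(b))$ has an unramified character of $J=T(F)$ as a quotient.
\end{theorem}

Thus Theorem \ref{thm regular} fails without the regularity assumption. We have no closed formula at non-regular parameters, and we do not treat representations without Iwahori-fixed vectors.

Earlier work on general $(\mu,b)$ concerns the top degree; besides the papers above see \cite{XZ}, \cite{HV} and \cite{HZZ}. Lower degrees have been computed in special cases, such as superbasic $b$ with minuscule $\mu$ \cite{Vie08, HV} and certain unitary Rapoport-Zink spaces \cite{Mul}. Sums over the weights below a polygon also occur in Kret's point counts on basic strata \cite{Kre} and in Orlik's formula for period domains \cite{Orl}.

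Our proofs rest on the unipotent categorical local Langlands correspondence, established in Zhu's preprint \cite{Zhu25}. It identifies the homology with Ext-groups of coherent sheaves, and our task is to determine these sheaves for all $b$. We state what we use in section \ref{sect notation}. In section \ref{sect reduction} we reduce to superbasic $b$, as one does for the dimension formula. Section \ref{sect local} describes the stack of parameters near a regular point. In section \ref{sect superbasic} we show that a superbasic class gives a line bundle and find its weight by a convexity argument. Theorems \ref{thm main} and \ref{thm regular} are proven in section \ref{sect decomposition}, and Theorem \ref{thm odd} in section \ref{sect odd}. We use (\ref{eq dim}) to recognise the trivial representation, so we do not obtain a new proof of it.

\section{Notation and conventions}\label{sect notation}

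All parabolic subgroups $P=MN$ and Levi subgroups $M$ of $G$ are defined over $F$ and contain $T$. They correspond to $\sigma$-stable subgroups $\hat P=\hat M\hat N$ and $\hat M$ of $\hat G$ containing $\hat T$. By a \emph{base} $\Pi_M$ of $M$ we mean the set of $\sigma$-orbits in a $\sigma$-stable base of the roots of $\hat M$.

Following \cite{Kot}, we identify the basic $\sigma$-conjugacy classes of $M(L)$ with $\pi_1(M)_\sigma$. A class is \emph{superbasic} if it meets no proper Levi subgroup. Let $\beta\in\pi_1(M)_\sigma$ have Newton point $\xi$. The preimage of $\beta$ in $X_*(T)_\sigma$ is a coset of the lattice $\ZZ\Pi_M$. So it contains a unique element $\lfloor\beta\rfloor$, depending on the base, with
\begin{equation}\label{eq floor}
 \xi-\lfloor\beta\rfloor=\sum_{a\in\Pi_M}\theta_a\,a,\qquad0\le\theta_a<1.
\end{equation}

\begin{lemma}\label{lem superbasic}
The class $\beta$ is superbasic if and only if all $\theta_a$ are positive. In this case $2\sum\theta_a=|\Pi_M|=\defect_G(\beta)$.
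\end{lemma}

\begin{proof}
The class comes from the Levi subgroup with base $\Pi_M\setminus\{a\}$ if and only if some lift of $\beta$ differs from $\xi$ by an element of the span of this base. This means $\theta_a=0$. If $\beta$ is superbasic, then by \cite[\S3.1]{CKV} the group $M^{\mathrm{ad}}$ is a product of Weil restrictions of groups $\mathrm{PGL}_h$, the class is given on each factor by an integer prime to $h$, and its $\sigma$-centraliser in $M$ is anisotropic modulo the centre. The last property gives $\defect_G(\beta)=|\Pi_M|$. On each factor the $\theta_a$ are a permutation of $\frac1h,\dots,\frac{h-1}h$, which gives the sum.
\end{proof}

\begin{definition}
A \emph{$b$-pair} $(P,\beta)$ consists of a parabolic subgroup $P=MN$ and a superbasic class $\beta$ of $M(L)$ which is contained in the class of $b$ and whose Newton point is non-negative on the roots in $N$. It is \emph{standard} if $P\supset B$.
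\end{definition}

Every $b$-pair is $W^\sigma$-conjugate to a standard one.

\begin{lemma}\label{lem antidominant}
Let $M$ be the standard Levi subgroup whose base consists of the $a$ with $\theta_a>0$ in (\ref{eq eta}). Let $P^-$ be the opposite of the standard parabolic subgroup with Levi factor $M$, and $\beta^-$ the image of $\eta_b$ in $\pi_1(M)_\sigma$. Then $(P^-,\beta^-)$ is a $b$-pair with Newton point $w_0\nu$ and $\lfloor\beta^-\rfloor=\eta_b$. Moreover $\langle\rho,\mu+\eta_b\rangle=d$.
\end{lemma}

\begin{proof}
By \cite[\S6]{Kot} the class of $b$ contains a basic element of the centraliser of $w_0\nu$ with Newton point $w_0\nu$. Hence $\theta_a=0$ whenever $(a,w_0\nu)\ne0$. So $w_0\nu$ is central in $M$ and is the Newton point of $\beta^-$. Thus $\beta^-$ and $b$ have the same Newton and Kottwitz points in $G$. The rest follows from Lemma \ref{lem superbasic} and $\langle\rho,a\rangle=1$ for $a\in\Pi$.
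\end{proof}

We turn to the stacks of parameters. Let $H$ be $G$, a standard parabolic subgroup or a standard Levi subgroup. Write $\hat{\mathfrak h}=\mathrm{Lie}\,\hat H$, $\hat B_H=\hat B\cap\hat H$, and $\hat{\mathfrak u}_H$ for the Lie algebra of the unipotent radical of $\hat B_H$. With all equations and fibre products taken in the derived sense, put
\begin{gather*}
 \Loc_H=\{(g,n)\in\hat H\sigma\times\hat{\mathfrak h};\ \Ad(g)n=qn\}/\hat H,\qquad \cN_H=\hat{\mathfrak u}_H/\hat B_H,\\
 \St_H=\cN_H\times_{\hat{\mathfrak h}/\hat H}\cN_H,\qquad \widetilde\Loc_H=\Loc_H\times_{\hat{\mathfrak h}/\hat H}\cN_H .
\end{gather*}
The stack $\widetilde\Loc_H$ is also the pullback of $\St_H\to\cN_H\times\cN_H$ to the graph of the automorphism given by $\sigma$ and scaling by $q^{-1}$. We get maps
\[
 \St_H\xleftarrow{\ \delta\ }\widetilde\Loc_H\xrightarrow{\ \mathrm{pr}\ }\Loc_H
\]
and a functor $\Tr_H=\mathrm{pr}_*\delta^!$ on ind-coherent sheaves. Let $\Ounr$ be the structure sheaf of the closed substack $\hat G\sigma/\hat G=\{n=0\}$ of $\Loc_G$. Let $\cO(\lambda)$ be the line bundle attached to the character $\lambda$ of $\hat B$. The stack $\Loc_G$ lies over $\Spec\cZ$, where $\cZ=\cO(\hat G\sigma)^{\hat G}$.

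Let $\widetilde W=X_*(T)\rtimes W$ act on the apartment, with $t^\lambda$ translating by $\lambda$. We fix a $\sigma$-stable alcove $\fa$ at the origin, lying in the dominant or the antidominant chamber. The Iwahori-Hecke category is monoidal under convolution, and its standard objects $\Delta_x$, $x\in\widetilde W$, are invertible.

Let $I_b\subset J$ be an Iwahori subgroup and $\cH_b=\End_J(\text{c-Ind}_{I_b}^J\Lambda)$. In Zhu's category of sheaves on the stack of $G$-isocrystals, let $Q_b$ be the $!$-extension of $\text{c-Ind}_{I_b}^J\Lambda$ from the stratum of $b$. Let $S_\mu$ be the direct image of the Satake sheaf of $V_\mu$ from the stack of local shtukas of level $K$, and let $\Ch$ be the analogous functor on the Iwahori-Hecke category. We use the following results of Zhu \cite[\S\S3--5]{Zhu25}; the equivalence $\mathbb B$ is due to Bezrukavnikov \cite{Bez}. Conventions in the literature differ by replacing $\fa$ with $-\fa$ and Frobenius with its inverse. We fix them so that the statements read as below.

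\begin{theorem}[Bezrukavnikov, Zhu]\label{thm zhu}
The following holds, where isomorphisms of objects are understood up to shift.
\begin{enumerate}
\item $\Ch(A*A')\cong\Ch(A'*\sigma A)$. If $x\in\widetilde W$ is $\sigma$-straight and represents the class of $b$, then $\Ch(\Delta_x)\cong Q_b$.
\item $\RHom(Q_b,Q_b)=\cH_b$. If $b$ is basic and $b'$ is not, then $\RHom(Q_{b'},Q_b)=0$. There is an integer $c=c(\mu,b)$ with $\Ext^i(Q_b,S_\mu)\cong H_{c-i}^{I_b}$ as $\cH_b$-modules for all $i$.
\item There are a monoidal equivalence $\mathbb B_G$ from the Iwahori-Hecke category to coherent complexes on $\St_G$, and an equivalence $\mathbb L_G$ from unipotent sheaves on the stack of $G$-isocrystals to ind-coherent sheaves on $\Loc_G$, such that $\mathbb L_G\circ\Ch\cong\Tr_G\circ\mathbb B_G$.
\item For dominant $\lambda$, the object $\mathbb B_G(\Delta_{t^\lambda})$ is $\cO(\lambda)$ on the diagonal. For a simple reflection $w\in W$, the object $\mathbb B_G(\Delta_w)$ is the dualising sheaf of $Z_w$, the reduced union of the components of $\St_G$ indexed by $1$ and $w$.
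\item $\mathbb L_G(S_\mu)\cong V_\mu\otimes\Ounr$. If $b$ is basic, then $\mathbb L_G(Q_b)$ is a maximal Cohen-Macaulay coherent sheaf.
\end{enumerate}
\end{theorem}

The last assertion of (2) is base change, as $X_{\le\mu}(b)$ is the fibre over $b$ of the stack of local shtukas bounded by $\mu$. We write $\cQ_b=\cQ_b^G:=\mathbb L_G(Q_b)$. The algebra $\cZ$ maps to the centre of $\End(\cQ_b)=\cH_b$. The \emph{parameter} of an irreducible $\pi$ with $\pi^{I_b}\neq0$ is the point of $\Spec\cZ$ through which $\cZ$ acts on $\pi^{I_b}$.

\section{Reduction to the superbasic case}\label{sect reduction}

For a standard parabolic subgroup $P=MN$ we have maps $\Loc_M\xleftarrow{r}\Loc_P\xrightarrow{p}\Loc_G$.

\begin{proposition}\label{prop reduction}
If $(P,\beta)$ is a standard $b$-pair, then $\cQ_b^G\cong p_*r^*\cQ^M_\beta$ up to shift.
\end{proposition}

This is a version for sheaves of a theorem of He and Nie on cocenters of affine Hecke algebras \cite{HN}. The proof uses alcove walks as in \cite{Goe}. Let $D$ be a Weyl chamber and $y\in\widetilde W$. Write $y=w_1\cdots w_m\tau$ with simple affine reflections $w_i$ and $\tau$ of length zero, and put
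\[
 \Theta^D_y=\Delta_{w_1}^{\pm1}*\dots*\Delta_{w_m}^{\pm1}*\Delta_\tau .
\]
Here the $i$-th sign is $+$ exactly if the corresponding gallery from $\fa$ to $y\fa$ crosses its $i$-th wall in the direction of $D$. This object is isomorphic to $\Delta_z^{-1}*\Delta_{zy}$ for $z^{-1}\fa$ deep in $-D$, so it does not depend on the expression. If $\bar y\in W$ is the image of $y$, then
\begin{equation}\label{eq walk}
 \Theta^D_{yy'}\cong\Theta^D_y*\Theta^{\bar y^{-1}D}_{y'}.
\end{equation}

Let $C$ be the dominant chamber and $\fa_M\supset\fa$ the base alcove of $M$. We represent $\beta$ by an element $y=t^\lambda w$ of $X_*(T)\rtimes W_M$ which stabilises $\fa_M$.

\begin{lemma}\label{lem walk}
$\Ch(\Theta^C_y)\cong Q_b$ up to shift.
\end{lemma}

\begin{proof}
The affine map $e\mapsto y\sigma(e)-\nu$ has finite order and preserves $\fa_M$, so it fixes a point $e\in\fa_M$. We may move $e$ by any $\sigma$-invariant vector which is central in $M$. Hence we may assume that $e$ lies in an open alcove $z\fa\subset\fa_M$. Put $x=z^{-1}y\sigma(z)$. Then $x\sigma$ translates the line through $z^{-1}e\in\fa$ in direction $\bar z^{-1}\nu$ by $\bar z^{-1}\nu$. So $x$ is $\sigma$-straight, and every wall between $\fa$ and $x\fa$ is crossed in the direction of $\bar z^{-1}C$. Therefore $\Delta_x\cong\Theta_x^{\bar z^{-1}C}$. Applying (\ref{eq walk}) to $zx=y\sigma(z)$ gives
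\[
 \Theta^C_z*\Delta_x\cong\Theta^C_y*\Theta^{w^{-1}C}_{\sigma(z)} .
\]
A minimal gallery from $\fa$ to $\sigma(z)\fa$ stays in $\fa_M$. The chambers $C$ and $w^{-1}C$ give the same orientation to all walls not belonging to $M$. Thus the last factor is $\sigma(\Theta_z^C)$, and Theorem \ref{thm zhu}(1) proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop reduction}]
Consider $\St_M\xleftarrow{r'}\St_P\xrightarrow{p'}\St_G$. The groupoid $\St_P$ is the base change of $\St_M$ along the smooth map $\hat{\mathfrak p}/\hat P\to\hat{\mathfrak m}/\hat M$. The map $p'$ is a closed embedding of groupoids over $\cN_P=\cN_G$. Hence $p'_*r'^!$ is monoidal. It takes the objects described in Theorem \ref{thm zhu}(4) for $M$ to the corresponding objects for $G$, because the diagonal and the $Z_{w'}$ for simple reflections $w'\in W_M$ are the preimages of their analogues for $M$.

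By (\ref{eq walk}) we have $\Theta^C_y\cong\Delta_{t^{\lambda_1}}*\Delta_{t^{\lambda_2}}^{-1}*\Theta^C_w$, where $\lambda=\lambda_1-\lambda_2$ with dominant $\lambda_i$, and $\Theta^C_w$ is a word in the $\Delta_{w'}^{\pm1}$ for simple reflections $w'\in W_M$. The same word, read in the Hecke category of $M$, is the object $\Theta_y$ for $M$ and its dominant chamber. This is the standard object $\Delta_y^M$, since $y$ has length zero for $M$. We conclude that $\mathbb B_G(\Theta_y^C)\cong p'_*r'^!\,\mathbb B_M(\Delta^M_y)$.

Now
\[
 \widetilde\Loc_P=\St_P\times_{\St_G}\widetilde\Loc_G=\Loc_P\times_{\Loc_M}\widetilde\Loc_M ,
\]
so base change yields $\Tr_G\circ p'_*r'^!\cong p_*r^!\circ\Tr_M$. The map $r$ is quasi-smooth. Its relative tangent complex is an extension of two complexes of the form $[\mathrm{Lie}\,\hat N\to\mathrm{Lie}\,\hat N]$, so it has rank zero and trivial determinant. Thus $r^!\cong r^*$. The claim follows from Lemma \ref{lem walk} and Theorem \ref{thm zhu}(1),(3) for $G$ and $M$.
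\end{proof}

Note that the centre of $\hat M$ acts on $\mathbb B_M(\Delta^M_y)$ through $\lambda$. Hence $Z(\hat M)^\sigma$ acts on $\cQ^M_\beta$ through $\beta$.

\section{Regular parameters}\label{sect local}

Let $s\in\hat T\sigma$ be regular and let $R$ be the completed local ring of $\cZ$ at $s$. We indicate base change from $\cZ$ to $R$ by a subscript $s$. It commutes with $\RHom$ between coherent complexes. Local models of the following kind have been used by Hellmann \cite{Hel}; see also Hansen's discussion of the parameter of the trivial representation in \cite{Han}.

\begin{lemma}\label{lem local}
\begin{enumerate}
\item The elements of $\Pi_s$ are linearly independent.
\item There is a part $(x_a)_{a\in\Pi_s}$ of a regular system of parameters of $R$ such that $\Loc_{G,s}=\Spec(\cO)/\hat S$ with
\[
 \cO=R[n_a;\ a\in\Pi_s]/(x_an_a;\ a\in\Pi_s).
\]
The group $\hat S$ acts trivially on $R$ and on $n_a$ with weight $-a$.
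\item For standard $P$, the stack $\Loc_{P,s}$ is the disjoint union over the $W^\sigma$-conjugates $P'$ of $P$ of the stacks defined as in (2), but using only the $a$ in $\hat P'$. The map $p$ is given by $n_a=0$ for $a$ not in $\hat P'$. The map $r$ forgets the $n_a$ for $a$ in $\hat N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator $\Ad(s)$ permutes the root spaces of an orbit cyclically, so its eigenvalues on their sum are simple. For $a\in\Pi_s$ choose eigenvectors $e_a$, $f_a$ of weights $a$, $-a$ with eigenvalues $q$, $q^{-1}$. They generate a copy of $\mathfrak{sl}_2$. For $a'\ne a$ the element $[e_a,f_{a'}]$ is fixed by $s$ and has nonzero weight, so it vanishes. Thus $f_{a'}$ is a highest weight vector for this $\mathfrak{sl}_2$, and $(a,a')\le0$. Taking absolute values of the eigenvalues of $s$, we see that $\Pi_s$ lies in an open half-space. These two facts imply (1).

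(2) The coset $\hat S^\circ s$ is an \'etale slice at $s$, and the stabiliser $\hat S$ acts trivially on it. By Luna's theorem $R$ is the completed local ring of $\hat S^\circ s$ at $s$, and $(\hat G\sigma/\hat G)_s=\Spec(R)/\hat S$. For $g=\tau s$ the operator $\Ad(g)-q$ multiplies $e_a$ by $qx_a$, where $x_a=a(\tau)-1$. On the other eigenspaces of $\Ad(s)$ it is invertible over $R$. By (1) the $x_a$ have independent differentials.

(3) Each component of the fixed locus of $s$ in $\hat G/\hat P$ is projective and homogeneous under the torus $\hat S^\circ$, hence a reduced point. The corresponding parabolic subgroup contains $\hat S^\circ$ and so contains its centraliser $\hat T$. It is therefore a $W^\sigma$-conjugate of $\hat P$. The fixed locus of $g$ is thus finite \'etale over $R$, and we repeat the computation of (2) for each $\hat P'$.
\end{proof}

Coherent sheaves on $\Loc_{G,s}$ are $X_*(T)_\sigma$-graded $\cO$-modules. We write $\mathsf X(\eta)$ for the twist which raises all weights by $\eta$. In one variable, let
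\[
 \sA=\Lambda[x,n]/(xn),\qquad\sU=\sA/(n),\qquad\sS=\sA/(x),
\]
with $x$ of weight $0$ and $n$ of weight $-1$. The modules $\sU$ and $\sS$ have the free resolutions
\[
 \cdots\xrightarrow{x}\sA(-2)\xrightarrow{n}\sA(-1)\xrightarrow{x}\sA(-1)\xrightarrow{n}\sA
 \quad\text{and}\quad
 \cdots\xrightarrow{n}\sA(-1)\xrightarrow{x}\sA(-1)\xrightarrow{n}\sA\xrightarrow{x}\sA .
\]
From these we read off $\RHom(\mathsf X,\mathsf Y(-j))$ in the category of graded modules. It vanishes in all cases which are not listed.
\begin{equation}\label{eq table}
\begin{array}{c|l|l|l}
 &\mathsf Y=\sA&\mathsf Y=\sU&\mathsf Y=\sS\\ \hline
\mathsf X=\sA&\Lambda[x]\ (j=0)&\Lambda[x]\ (j=0)&\Lambda\ (j\le0)\\
 &\Lambda\ (j<0)&&\\ \hline
\mathsf X=\sU&\Lambda[x]\ (j=0)&\Lambda[x]\ (j=0)&\Lambda[1-2j]\ (j>0)\\
 &&\Lambda[-2j]\ (j>0)&\\ \hline
\mathsf X=\sS&\Lambda\ (j<0)&\Lambda[-1-2j]\ (j\ge0)&\Lambda\ (j\le0)\\
 &&&\Lambda[-2j]\ (j>0)
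\end{array}
\end{equation}
For complexes $\mathsf X_a$ of graded $\sA$-modules, $a\in\Pi_s$, we denote by $\boxtimes\mathsf X_a$ the base change of $\bigotimes_a\mathsf X_a$ along the flat map $\Lambda[x_a;\,a\in\Pi_s]\to R$. The complex $\RHom((\boxtimes\mathsf X_a)(\eta),(\boxtimes\mathsf Y_a)(\eta'))$ vanishes unless $\eta'=\eta-\sum j_aa$ with integers $j_a$. In that case it is the base change of $\bigotimes_a\RHom(\mathsf X_a,\mathsf Y_a(-j_a))$.

\begin{definition}\label{def module}
An element $s\in\hat T\sigma$ is \emph{principal for $M$} if $\Pi_s$ contains a base $\Pi_M$ of $M$. Let $s$ be regular and principal for $M$, and let $(P,\beta)$ be a $b$-pair with Levi factor $M$. Using this base we put
\[
 \sQ(P,\beta)=(\boxtimes\mathsf X_a)(\lfloor\beta\rfloor),\qquad
 \mathsf X_a=\begin{cases}\sS&\text{if }a\in\Pi_M,\\ \sA&\text{if $a$ lies in }\hat N,\\ \sU&\text{if $a$ does not lie in }\hat P.\end{cases}
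\]
\end{definition}

The endomorphism ring of $\sQ(P,\beta)$ is a quotient of $R$, hence local.

\begin{lemma}\label{lem parabolic}
Let $s$ be regular and principal for $M$, and let $\xi$ be $\sigma$-invariant and central in $M$. Let $\Pi_s\setminus\Pi_M=\Sigma^+\sqcup\Sigma^-$ with $\pm(a,\xi)\ge0$ for $a\in\Sigma^\pm$. Then there is a parabolic subgroup $P=MN$ such that $\xi$ is non-negative on the roots in $N$ and the elements of $\Pi_s$ lying in $\hat N$ are those of $\Sigma^+$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem local}(1) there is a $\sigma$-invariant vector $\xi'$ with centraliser $M$ and $\pm(a,\xi')>0$ on $\Sigma^\pm$. Take the parabolic subgroup of $\xi+\epsilon\xi'$ for small $\epsilon>0$.
\end{proof}

Finally we describe the elements which are principal for $G$. Fix a square root of $q$ and view $2\rho$ as a cocharacter of $\hat T$. Up to conjugacy these elements are the $zq^\rho\sigma$ with $z\in Z(\hat G)$. They are regular and have $\Pi_s=\Pi$. The class of $zq^\rho\sigma$ only depends on the image of $z$ in $Z(\hat G)_\sigma=\Spec\Lambda[\pi_1(G)^\sigma]$. We call the closed subset of $\Spec\cZ$ formed by these classes the \emph{principal locus}.

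\section{The superbasic case}\label{sect superbasic}

\begin{proposition}\label{prop superbasic}
Let $b$ be superbasic in $G$. Then $\cQ_b$ is supported over the principal locus, and $\cQ_{b,s}\cong\sQ(G,b)$ for every $s$ which is principal for $G$.
\end{proposition}

\begin{corollary}\label{cor summands}
Let $b$ be arbitrary and let $(P,\beta)$ be a standard $b$-pair. After a shift of $\cQ_b$ we have for all regular $s$
\[
 \cQ_{b,s}\cong\bigoplus_w\sQ({}^wP,{}^w\beta),
\]
where $w$ runs through the classes in $W^\sigma/W_M^\sigma$ such that $s$ is principal for ${}^wM$. In particular the module of any $b$-pair, whenever it is defined, is a direct summand of $\cQ_{b,s}$ up to shift.
\end{corollary}

\begin{proof}[Proof of the corollary, assuming the proposition for $M$]
Combine Proposition \ref{prop reduction} with Lemma \ref{lem local}(3). The component of $P'={}^wP$ contributes only if $s$ is principal for ${}^wM$. Then $\cQ^M_\beta$ gives the factors $\sS$ and the twist. The pullback $r^*$ adds a factor $\sA$ for each $a$ in $\hat N'$, and $p_*$ adds a factor $\sU$ for each $a$ not in $\hat P'$.
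\end{proof}

\begin{proof}[Proof of Proposition \ref{prop superbasic}]
We use induction on $|\Pi|$, so the corollary is available for all non-basic classes of $G$. As $J_b$ is anisotropic modulo the centre, $J/I_b\cong\pi_1(G)^\sigma$ and
\begin{equation}\label{eq end}
 \End(\cQ_b)=\Lambda[\pi_1(G)^\sigma].
\end{equation}

\emph{Step 1: the support.} Since $\cQ_b$ is maximal Cohen-Macaulay, its support is a union of irreducible components of $\Loc_G$. By (\ref{eq end}) its image in $\Spec\cZ$ has dimension at most $\rk\pi_1(G)^\sigma$.

For fixed nilpotent $n$, the element $g$ runs through a coset of the centraliser of $n$. So every nonempty stratum of $\Loc_G$ on which the orbit of $n$ is fixed is smooth of dimension zero, and the irreducible components of $\Loc_G$ are the closures of the connected components of these strata. Now $G^{\mathrm{ad}}$ is a product of Weil restrictions of groups $\mathrm{PGL}_{h_i}$. If $n$ has $m_i$ Jordan blocks in the $i$-th factor, the image of such a component in $\Spec\cZ$ has dimension $\rk\pi_1(G)^\sigma+\sum(m_i-1)$. Hence only components with generically regular $n$ occur. If $n$ is the regular nilpotent element of the pinning, then $g$ is the product of a unipotent element of $\hat B$ and an element of $Z(\hat G)q^\rho\sigma$. So $\cQ_b$ is supported over the principal locus.

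\emph{Step 2: freeness.} Let $s$ satisfy $\Pi_s=\Pi$. By Step 1 the module $\cQ_{b,s}$ is supported on the zero set of $(x_a;\,a\in\Pi)$, which is a minimal prime of the reduced ring $\cO$. Having no embedded primes, it is annihilated by this ideal. Thus it is a graded maximal Cohen-Macaulay module over the polynomial ring in the $n_a$ over the regular local ring $R/(x_a;\,a\in\Pi)$. It is therefore a direct sum of modules $(\boxtimes\sS)(\eta)$. By the observation at the end of section \ref{sect reduction}, each $\eta$ maps to $\kappa$.

\emph{Step 3: the weight.} We show that $\eta=\lfloor b\rfloor$ for each summand. The argument is modelled on the use of nearest points in the theory of windows \cite{HL, SVdB}. Let $\xi=\eta+\sum\theta_aa$ be the point of minimal norm in the cube $\eta+\sum_{a\in\Pi}[0,1]\,a$. Minimality means that
\[
 (a,\xi)\ge0\ \text{ if }\theta_a=0,\qquad(a,\xi)=0\ \text{ if }0<\theta_a<1,\qquad(a,\xi)\le0\ \text{ if }\theta_a=1 .
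\]
If $\xi$ is central, then $\xi=\nu$. In this case no $\theta_a$ is an integer by Lemma \ref{lem superbasic}, and $\eta=\lfloor b\rfloor$.

Assume that $\xi$ is not central. Let $M$ be the standard Levi subgroup with base $\{a;\ 0<\theta_a<1\}$. Let $\beta\in\pi_1(M)_\sigma$ be the image of $\eta'=\eta+\sum_{\theta_a=1}a$. Then $\beta$ has Newton point $\xi$, we have $\lfloor\beta\rfloor=\eta'$, and $\beta$ is superbasic by Lemma \ref{lem superbasic}. Choose $P$ by Lemma \ref{lem parabolic} with $\Sigma^+=\{a;\ \theta_a=0\}$. Then $(P,\beta)$ is a $b'$-pair for a non-basic class $b'$, so $\sQ(P,\beta)$ is a summand of $\cQ_{b',s}$ up to shift. According to the three cases above, the factors of $\RHom(\sQ(P,\beta),(\boxtimes\sS)(\eta))$ are
\[
 \RHom(\sA,\sS),\qquad\RHom(\sS,\sS),\qquad\RHom(\sU,\sS(-1)).
\]
By (\ref{eq table}) each of them is one-dimensional. Hence $\RHom(\cQ_{b'},\cQ_b)\ne0$, contradicting Theorem \ref{thm zhu}(2).

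\emph{Step 4: the multiplicity.} The ring (\ref{eq end}) is commutative, so $\cQ_{b,s}$ is either $0$ or $\sQ(G,b)$. It follows that $\cZ\to\End(\cQ_b)$ is surjective, as this can be checked after completion. So $\Spec\Lambda[\pi_1(G)^\sigma]$ is a closed subscheme of $\Spec\cZ$ contained in the principal locus. It is equidimensional, and the principal locus is the image of a scheme isomorphic to it. Counting irreducible components, we see that the two sets agree. Thus $\cQ_{b,s}\neq0$ for all principal $s$.
\end{proof}

\section{Decomposition of the homology}\label{sect decomposition}

Now let $b$ be arbitrary. We shift $\cQ_b$ once and for all so that Corollary \ref{cor summands} holds for a standard conjugate of $(P^-,\beta^-)$, and we adjust $c=c(\mu,b)$ accordingly. Let $s$ be regular. By Theorem \ref{thm zhu} we have an isomorphism of modules over $\cH_{b,s}=\End(\cQ_{b,s})$
\begin{equation}\label{eq homology}
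 (H_k^{I_b})_s\cong\bigoplus_{\lambda\in X_*(T)_\sigma}V_\mu(\lambda)\otimes\Ext^{c-k}\big(\cQ_{b,s},(\boxtimes\sU)(\lambda)\big).
\end{equation}

\begin{lemma}\label{lem blocks}
Let $(P,\beta)$ and $(P',\beta')$ be $b$-pairs with $\RHom(\sQ(P,\beta),\sQ(P',\beta'))\ne0$. Then their Newton points $\xi$, $\xi'$ are equal, $\lfloor\beta\rfloor=\lfloor\beta'\rfloor$ and $\Pi_M=\Pi_{M'}$.
\end{lemma}

\begin{proof}
We have $\lfloor\beta'\rfloor-\lfloor\beta\rfloor\in\ZZ\Pi_s$, so $\xi'-\xi=\sum_{a\in\Pi_s}\gamma_aa$ with rational $\gamma_a$. Consider the factor of $\sQ(P,\beta)$ at $a$, and use (\ref{eq table}) and (\ref{eq floor}). If it is $\sA$, then $(a,\xi)\ge0$ and $\gamma_a\ge0$. If it is $\sU$, then $(a,\xi)\le0$ and $\gamma_a\le0$. If it is $\sS$, then $(a,\xi)=0$. Thus $(\xi'-\xi,\xi)\ge0$. As $\xi$ and $\xi'$ are both conjugate to $\nu$, they have the same norm, and so $\xi=\xi'$. The coefficients in (\ref{eq floor}) for $\beta$ and $\beta'$ then differ by integers, hence they are equal. Now apply Lemma \ref{lem superbasic}.
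\end{proof}

Let $\pi$ be irreducible and Iwahori-spherical with parameter $s$. The simple $\cH_{b,s}$-module $\pi^{I_b}$ corresponds to a unique isomorphism class of indecomposable summands $\sQ=\sQ(P,\beta)$ of $\cQ_{b,s}$, namely the one whose idempotents act nontrivially on it. Let $\xi$ be the Newton point of $\beta$ and $\eta=\lfloor\beta\rfloor$. By our normalisation $\eta$ is $W^\sigma$-conjugate to $\eta_b$. For $a\in\Pi_s$ we define a complex $\sK_a$ and a pair $(p_a,p_a')$ as follows.
\begin{equation}\label{eq types}
\begin{array}{l|c|l|l}
\text{condition on }a&\text{factor of }\sQ&\sK_a&(p_a,p'_a)\\ \hline
a\in\Pi_M&\sS&\sS&(1,1)\\
(a,\xi)=0,\ a\text{ not in }\hat P&\sU&\sS=\cone(x\colon\sU\to\sA)&(1,1)\\
(a,\xi)=0,\ a\text{ in }\hat N&\sA&\sS(-1)=\ker(\sA\to\sU)&(0,u)\\
(a,\xi)>0&\sA&\cone(x\colon\sA\to\sA)&(1,0)\\
(a,\xi)<0&\sU&\cone(x\colon\sU\to\sU)&(1,1+u)
\end{array}
\end{equation}

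\begin{proposition}\label{prop formula}
With these data, the formula of Theorem \ref{thm regular} holds with $2d$ replaced by $c-\defect_G(b)$.
\end{proposition}

\begin{proof}
Complete the $x_a$ to a regular system of parameters of $R$. Let $\sK$ be the tensor product of $(\boxtimes\sK_a)(\eta)$ with the Koszul complex of the additional parameters. By Lemma \ref{lem parabolic}, every choice of factors $\sA$ or $\sU$ in the second and third rows of (\ref{eq types}) comes from a $b$-pair $(P',\beta)$. By Corollary \ref{cor summands}, $\sK$ therefore lies in the thick subcategory generated by $\cQ_{b,s}$. This implies for every coherent complex $\mathsf F$
\begin{equation}\label{eq tensor}
 \RHom(\sK,\mathsf F)\cong\RHom(\cQ_{b,s},\mathsf F)\otimes^{L}_{\cH_{b,s}}\RHom(\sK,\cQ_{b,s}).
\end{equation}

Let $\cQ'$ be the sum of those summands of $\cQ_{b,s}$ which have the same $\xi$ and $\eta$ as $\sQ$. By Lemma \ref{lem blocks} the ring $\End(\cQ')$ is a direct factor of $\cH_{b,s}$, and $\RHom(\sK,-)$ vanishes on the other summands. The summands of $\cQ'$ can differ from $\sQ$ only by exchanging $\sA$ and $\sU$ in the second and third rows. But
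\[
 \RHom(\sS,\sA)=0=\RHom(\sS(-1),\sU),
\]
whereas $\RHom(\sK,\sQ)$ is one-dimensional. Hence $\RHom(\sK,\cQ_{b,s})$ is a shift of the simple module dual to $\pi^{I_b}$.

Take $\mathsf F=(\boxtimes\sU)(\lambda)$. By the middle column of (\ref{eq table}), the complex $\RHom(\cQ',\mathsf F)$ vanishes unless $\lambda=\eta-\sum j_aa$ with all $j_a\ge0$. In that case it is a single module $E_\lambda$ placed in degree $|\Pi_M|+2|j|=\defect_G(b)+2|j|$. By (\ref{eq homology}) the module $V_\mu(\lambda)\otimes E_\lambda$ is a summand of $(H_k^{I_b})_s$ for
\[
 k=c-\defect_G(b)-2|j|.
\]

Formula (\ref{eq tensor}) now computes $\Tor_i(E_\lambda,(\pi^{I_b})^\vee)$ factor by factor. In the five rows of (\ref{eq types}), the factor at $a$ contributes
\[
 2j_a+1,\quad 2j_a+1,\quad 2j_a,\quad 2j_a+1,\quad 2j_a+1
\]
to the sum of the degrees of $E_\lambda$ and $\RHom(\sK,\sQ)$, which is the degree of $\Tor_0$. On the other hand $\RHom(\sK_a,\sU(-j_a))$ has one-dimensional cohomology in the following degrees, and no other cohomology.
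\begin{itemize}
\item First and second row: degree $2j_a+1$.
\item Third row: degree $2j_a-1$ if $j_a>0$.
\item Fourth row: degree $1$ if $j_a=0$.
\item Fifth row: degree $1$ if $j_a=0$, and degrees $2j_a$ and $2j_a+1$ if $j_a>0$.
\end{itemize}
The additional Koszul factors shift both sides by the same amount. Therefore
\[
 \sum_i\dim\Tor_i\big(E_\lambda,(\pi^{I_b})^\vee\big)\,u^i=\prod_{j_a=0}p_a\prod_{j_a>0}p'_a .
\]
The representations generated by their $I_b$-fixed vectors form a direct factor of the category of smooth representations, and this factor is equivalent to the category of $\cH_b$-modules \cite{Bor}. So $\Ext^i_J(H_k,\pi)$ is dual to $\Tor_i^{\cH_b}(H_k^{I_b},(\pi^{I_b})^\vee)$. The latter may be computed after the flat base change to $R$. Summing over $\lambda$ finishes the proof.
\end{proof}

It remains to determine $c$ and to find the trivial representation.

\begin{lemma}\label{lem trivial}
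Let $s=q^\rho\sigma$ and let $\pi$ correspond to the summand $\sQ(P^-,\beta^-)$. Then $\pi$ is a character which factors through the Kottwitz map $J\to\pi_1(G)^\sigma$.
\end{lemma}

\begin{proof}
The assertion does not involve $\mu$. We choose $\mu$ with image $\kappa$ so deep in the dominant chamber that $V_\mu(\eta_b)\ne0$ and that all coefficients of $\mu-\nu$ with respect to $\Pi$ are positive. By \cite{Nie18} (see also \cite{CKV} and \cite{HZ}) the Kottwitz map then identifies the set of connected components of $X_{\le\mu}(b)$ with a coset of $\pi_1(G)^\sigma$. As the zeroth cohomology sheaf of $\IC_\mu$ is constant, $J$ acts on $H_0$ through $\pi_1(G)^\sigma$.

On $X_{\mu'}(b)$ the complex $\IC_\mu$ lies in degrees between $0$ and $\langle2\rho,\mu-\mu'\rangle$. By (\ref{eq dim}) for all $\mu'\le\mu$ we thus have $H_k=0$ unless $0\le k\le2d$.

Let $\varepsilon\in\cH_{b,s}$ be the idempotent of $\sQ(P^-,\beta^-)$. This module only has factors $\sS$ and $\sU$. By (\ref{eq table}) and (\ref{eq homology}), $\varepsilon$ acts nontrivially on $(H_k^{I_b})_s$ for $k=c-\defect_G(b)-2|j|$ whenever $j\in\NN_0^\Pi$ and $\eta_b-\sum j_aa$ is a weight of $V_\mu$. This applies to the weight $\eta_b$, where $|j|=0$. It also applies to the lowest weight $w_0\mu$, where $|j|=\langle\rho,\eta_b+\mu\rangle=d$ by Lemma \ref{lem antidominant}. The two degrees differ by $2d$, so the smaller one is $0$.

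Hence $\varepsilon$ acts nontrivially on $(H_0^{I_b})_s$. This action factors through the commutative quotient $\Lambda[\pi_1(G)^\sigma]_s$ of $\cH_{b,s}$, so some character of this quotient takes the value $1$ on $\varepsilon$. The only simple module on which $\varepsilon$ acts nontrivially is $\pi^{I_b}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm main} and \ref{thm regular}]
Let $\pi$ be as in Lemma \ref{lem trivial}. The connected components of the affine Grassmannian give a grading of $H_k$ by $\pi_1(G)$, and $J$ shifts this grading through the Kottwitz map. Extending $\pi$ to a character of $\pi_1(G)$, we get $H_k\otimes\pi\cong H_k$. Therefore $P(\mu,b,\mathbf 1)=P(\mu,b,\pi)$.

For the pair $(P^-,\beta^-)$ we have $\Pi_s=\Pi$, $\xi=w_0\nu$ and $\eta=\eta_b$, and only the first, second and fifth rows of (\ref{eq types}) occur. So Proposition \ref{prop formula} gives the formula of Theorem \ref{thm main} with $c-\defect_G(b)$ in place of $2d$.

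If $X_{\le\mu}(b)$ is empty, all sums in Proposition \ref{prop formula} vanish and the value of $c$ is irrelevant. Otherwise $H_0$ has the trivial representation as a quotient, so the lowest power of $v$ in $P(\mu,b,\mathbf 1)$ is $v^0$. In our formula the lowest power comes from the weight $w_0\mu$ and has exponent $c-\defect_G(b)-2d$. Thus $c-\defect_G(b)=2d$. Since $c$ does not depend on $s$ or $\pi$, both theorems follow.
\end{proof}

\section{Odd homology at non-regular parameters}\label{sect odd}

\begin{proof}[Proof of Theorem \ref{thm odd}]
Put $\lambda=m\lambda_0$ and $\hat{\mathfrak u}=\hat{\mathfrak u}_G$. By Proposition \ref{prop reduction} for $P=B$ we have $\cQ_b\cong p_*\cO(\lambda)$ up to shift.

The fibre product $\Loc_B\times_{\Loc_G}(\hat G/\hat G)$ is the total space over $\hat B/\hat B$ of the complex $\mathcal E[-2]$, where
\[
 \mathcal E=\big[\,\fg/\fb\xrightarrow{\ \Ad(g)-q\ }\fg/\fb\,\big]
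\]
is placed in degrees $-1$ and $0$. The stacks $\hat G/\hat G$ and $\hat B/\hat B$ have trivial dualising complexes. By base change $p^!\Ounr$ is the direct image of the dualising complex of the fibre product. Its direct image on $\hat B/\hat B$ is the dual of $\Sym(\mathcal E^\vee[2])$, that is $\bigoplus_i\Sym^i(\mathcal E)[-2i]$. Up to shift we obtain
\begin{equation}\label{eq koszul}
 \RHom(\cQ_b,V_\mu\otimes\Ounr)\cong\bigoplus_{i\ge0}R\Gamma\big(\hat B/\hat B,\ V_\mu\otimes\cO(-\lambda)\otimes\Sym^i\mathcal E\big)[-2i].
\end{equation}
Since $(\fg/\fb)^\vee\cong\hat{\mathfrak u}$, the complex $\bigoplus_i\Sym^i\mathcal E$ is the Koszul complex of the six equations defining
\[
 Y=\{(g,n)\in\hat B\times\hat{\mathfrak u};\ \Ad(g)n=q^{-1}n\}.
\]

These equations do not form a regular sequence. Indeed, let $\alpha_1$ be the short and $\alpha_2$ the long simple root of $\hat G$, and choose $t\in\hat T$ with $\alpha_1(t)=1$ and $\alpha_2(t)=q^{-1}$. The $\hat B$-conjugacy class of $t$ has dimension $5$. The $q^{-1}$-eigenspace of $t$ in $\hat{\mathfrak u}$ is the sum of the four root spaces of $\alpha_2+l\alpha_1$, $0\le l\le3$. Hence $\dim Y\ge9$, while the expected dimension is $8$. So the Koszul complex has a nonzero cohomology sheaf in degree $-1$.

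The variety $\hat G\times^{\hat B}(\hat B\times\hat{\mathfrak u})$ is projective over $\hat G\times\fg$, and $\cO(-\lambda_0)$ is ample on it. By Serre's theorems, for $m\gg0$ the induced Koszul complex twisted by $\cO(-\lambda)$ has nonzero hypercohomology in degree $-1$. Choose $\mu$ such that the dual of $V_\mu$ occurs in this $\hat G$-module. Then the right hand side of (\ref{eq koszul}) has cohomology in an odd degree.

In particular $X_{\le\mu}(b)$ is nonempty, so $V_\mu(\lambda)\ne0$ by Mazur's inequality. Restricting to regular semisimple $g$, we see that the summand $i=0$ of (\ref{eq koszul}) has cohomology in degree $0$. By Theorem \ref{thm zhu} the groups $H_k^{I_b}$ are therefore nonzero in degrees of both parities. They are finitely generated over $\cZ$ by (\ref{eq koszul}), hence over $\cH_b=\Lambda[X_*(T)]$. So each nonzero one has a character as a quotient.
\end{proof}

\begin{remark}
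In this example $J_b$ is a torus. The reduction method of \cite{He} then decomposes the preimage of $X_{\le\mu}(b)$ in the affine flag variety into iterated $\mathbb A^1$- and $\mathbb G_m$-fibrations over discrete sets, so all Frobenius weights on $H_k$ are even. Theorem \ref{thm odd} thus also shows that the homology of $X_{\le\mu}(b)$ need not be pure.
\end{remark}

\end{document}
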